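\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\mcg}{\operatorname{MCG}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Finitely Generated Subgroups of the Genus Two Torelli Group are Undistorted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
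We prove that every finitely generated subgroup of the genus $2$ Torelli group is undistorted in the mapping class group. In particular, the purely pseudo-Anosov ones are convex cocompact. We also show that the genus $2$ symplectic representation splits over every Bianchi group of odd discriminant, and that finitely generated, purely pseudo-Anosov subgroups of these lifts are convex cocompact.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed surface. The convex cocompact subgroups $G<\mcg(S)$, introduced by Farb and Mosher \cite{FM}, are exactly those whose $\pi_1S$--extension is hyperbolic \cite{FM,Ham,MS}. Such a group is finitely generated and \emph{purely pseudo-Anosov}, meaning that each of its elements of infinite order is pseudo-Anosov. Farb and Mosher \cite[Question~1.5]{FM} asked whether these two properties suffice.

Positive answers are known inside several particular subgroups: point-pushing subgroups and some of their extensions \cite{KLS,DKL,LR,Ryang}, certain right-angled Artin groups \cite{KMT}, the genus $2$ Goeritz group \cite{Tsh}, and the genus $2$ handlebody group \cite{CL}. Bestvina, Bromberg, Kent and Leininger \cite{BBKL} showed that the only issue is distortion: a finitely generated, purely pseudo-Anosov subgroup is convex cocompact as soon as it is undistorted. The closest work to the present paper is that of Chesser and Leininger \cite{CL}. They establish undistortion in the handlebody setting from the pseudo-Anosov hypothesis, an action on a tree, and distance formulas.

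From now on $S$ has genus $2$. Let $\Psi\colon\mcg(S)\to\Sp_4(\Z)$ be the action on homology. Its kernel is the \emph{Torelli group} $\I$, which Mess \cite{Mess} showed to be free of infinite rank. Our main result shows that distortion never occurs in $\I$, with no assumption on Nielsen--Thurston types.

\begin{theorem}\label{thm:main}
Let $G<\mcg(S)$ be finitely generated, with $\Psi(G)$ finite. Then $G$ is undistorted in $\mcg(S)$. Moreover, there is a coarsely Lipschitz retraction $\mcg(S)\to G$.
\end{theorem}

This answers Farb and Mosher's question for the genus $2$ Torelli group.

\begin{cor}\label{cor:cc}
For $G$ as in Theorem~\ref{thm:main}, the following are equivalent.
\begin{enumerate}
\item $G$ is purely pseudo-Anosov.
\item $G$ is convex cocompact.
\item The $\pi_1S$--extension of $G$ is hyperbolic.
\item The $\pi_1S$--extension of $G$ contains no $\Z^2$.
\end{enumerate}
\end{cor}

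The same model of Teichm\"uller space gives a second family, on which $\Psi$ is injective. Let $D\equiv3\pmod 4$ be a positive squarefree integer, and let $\OO$ be the ring of integers of $\Q(\sqrt{-D})$. The action of the Bianchi group $\SL_2(\OO)$ on $\OO^2\cong\Z^4$ makes it a subgroup of $\Sp_4(\Z)$; see \S\ref{S:bianchi}.

\begin{theorem}\label{thm:bianchi}
There is a homomorphism $\sigma\colon\SL_2(\OO)\to\mcg(S)$ such that $\Psi\circ\sigma$ is the inclusion. It has the following properties.
\begin{enumerate}
\item If $\gamma$ has a complex eigenvalue $\mu$ with $|\mu|>1$ and $\mu^n\notin\R$ for all $n\geq1$, then $\sigma(\gamma)$ is pseudo-Anosov.
\item Every finitely generated, purely pseudo-Anosov subgroup of $\sigma(\SL_2(\OO))$ is convex cocompact.
\end{enumerate}
\end{theorem}

Thus the genus $2$ mapping class group contains infinitely many commensurability classes of hyperbolic $3$--manifold groups that act faithfully on homology. For embeddings of $3$--manifold groups into other mapping class groups, see Bridson \cite{Bridson} and Kent and Leininger \cite{KL}. We do not claim that $\sigma$ is type-preserving in the sense of \cite{KL}.

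The restriction to genus $2$ in Theorem~\ref{thm:main} is necessary. In higher genus the Torelli group is itself finitely generated and at least exponentially distorted \cite{BFP}. Our results fall short of the larger problems behind \cite{CL}: we settle neither Farb and Mosher's question in general, nor its restriction to handlebody groups of higher genus \cite[Question~5]{KLshadows}.

\subsection{Attributions}
The description of Torelli space in \S\ref{S:model} is due to Mess, and the real algebraic geometry in \S\ref{S:crossings} is standard. The contribution here is to combine them into a distortion estimate. The idea behind Theorem~\ref{thm:bianchi}, of looking for a totally geodesic submanifold that misses the degenerate locus, was suggested by Agol for complex hyperbolic completions of moduli spaces; see \cite[\S1.1.2]{KL}.

\section{Proof of Theorem~\ref{thm:main}}

The proof has three steps. In \S\ref{S:model} we recall that $\I$ is the fundamental group of Siegel space with infinitely many submanifolds removed. Filling in all but finitely many of them gives a semialgebraic set, and its fundamental group is a free retract of $\I$ (Lemma~\ref{lem:fill}). In \S\ref{S:crossings} we show that a generator of $\mcg(S)$ makes only bounded progress in the universal cover of this set, wherever in the group it is applied (Proposition~\ref{prop:lip}). In \S\ref{S:finish} we deduce the theorem and its corollary.

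\subsection{A model for the Torelli group}\label{S:model}

Let $\T$ be the Teichm\"uller space of $S$, and let $\omega$ be the intersection form on $H=H_1(S;\Z)$. \emph{Siegel space} $\h$ is the set of complex structures $J$ on $H\otimes\R$ that preserve $\omega$ and satisfy $\omega(u,Ju)>0$ for all $u\ne0$. A symplectic basis identifies $\h$ with the convex open set
\[
\{\tau\in\operatorname{Sym}_2(\C):\im\tau>0\}\subset\R^6,
\]
on which $\Sp_4(\R)$ acts by fractional linear transformations. The period map $p\colon\T\to\h$ satisfies $p(gX)=\Psi(g)p(X)$.

Each $\omega$--orthogonal splitting $H=H'\oplus H''$ into sublattices of rank $2$ determines a \emph{mirror}. This is the set of $J\in\h$ that preserve $H'\otimes\R$ and $H''\otimes\R$. The mirrors are the $\Sp_4(\Z)$--translates of the set of diagonal matrices $\tau$. Each is a closed, connected submanifold of real codimension $2$. A \emph{meridian} of a mirror is a based loop freely homotopic to the boundary of a small transverse disk. Write $\D$ for the union of all the mirrors. We use the following result of Mess \cite[Proposition~4 and its proof]{Mess}.

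\begin{theorem}[Mess]\label{thm:mess}
The mirrors are pairwise disjoint and form a locally finite family. The map $p\colon\T\to\h\setminus\D$ is a universal covering with deck group $\I$. The group $\I=\pi_1(\h\setminus\D)$ is free on a set of meridians $\{t_m\}$, one for each mirror $m$.
\end{theorem}

Fix a finite set $F$ of mirrors, and put
\[
U=\h\setminus\bigcup_{m\in F}m,\qquad Q=\pi_1U,\qquad \I_F=\langle t_m: m\in F\rangle.
\]
The inclusion $\h\setminus\D\subset U$ induces a homomorphism $q\colon\I\to Q$.

\begin{lemma}\label{lem:fill}
The restriction of $q$ to $\I_F$ is an isomorphism onto $Q$.
\end{lemma}

\begin{proof}
The mirrors not in $F$ form a closed submanifold of $U$ of codimension $2$. By transversality, $q$ is surjective and its kernel is normally generated by the meridians of these mirrors. A mirror is connected, so all its meridians are conjugate up to inversion. Hence $\ker q$ is the normal closure of $\{t_m:m\notin F\}$. The lemma follows because the $t_m$ form a free basis of $\I$.
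\end{proof}

Let $\widetilde U$ be the universal cover of $U$. Since $\T$ is simply connected, $p$ lifts to a map $\tilde p\colon\T\to\widetilde U$. With compatible choices of base points,
\begin{equation}\label{E:equiv}
\tilde p(hX)=q(h)\,\tilde p(X)\qquad\text{for all }h\in\I,\ X\in\T.
\end{equation}
The full mapping class group does not act on $\widetilde U$. Nevertheless, $\tilde p$ is defined on its entire orbit in $\T$, and this is what we use.

\subsection{Counting crossings}\label{S:crossings}

Since $F$ is finite, $U$ is an open semialgebraic subset of $\R^6$. We need two facts about semialgebraic sets \cite[Theorems~9.2.1 and~9.3.2]{BCR}.

\begin{itemize}
\item \emph{Triangulation.} A compact semialgebraic set has a finite semialgebraic triangulation in which a given semialgebraic subset is a union of open simplices.
\item \emph{Uniform finiteness.} If $A\subset\R^k\times\R^l$ is semialgebraic, then the number of connected components of $\{t:(x,t)\in A\}$ is finite and bounded independently of $x\in\R^k$.
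\end{itemize}

\begin{lemma}\label{lem:cover}
The set $U$ is a finite union of contractible open semialgebraic sets $U_1,\dots,U_k$.
\end{lemma}

\begin{proof}
View $U$ as an open subset of the sphere $S^6$ by stereographic projection. Triangulate $S^6$ so that $U$ is a union of open simplices. For each open simplex $\Delta\subset U$, take the union of the open simplices having $\Delta$ as a face. This set is open and semialgebraic, and it contracts to the barycenter of $\Delta$. Each of its simplices meets $U$, because $U$ is open, and therefore lies in $U$. These finitely many sets cover $U$.
\end{proof}

Define a graph $\N$ as follows. For each $i$, it has a vertex for every component of the preimage of $U_i$ in $\widetilde U$. Two distinct vertices are joined by an edge when the corresponding open sets intersect.

\begin{lemma}\label{lem:nerve}
The graph $\N$ is connected, and any orbit map $Q\to\N$ is a quasi-isometry.
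\end{lemma}

\begin{proof}
The vertices form an open cover of the connected space $\widetilde U$, so $\N$ is connected. Since $U_i$ is simply connected, $Q$ permutes the vertices over $U_i$ freely and transitively.

Fix a vertex $V$ over $U_i$. It maps homeomorphically to $U_i$. The lift to $V$ of a component of $U_i\cap U_j$ lies in exactly one vertex over $U_j$, and every neighbor of $V$ over $U_j$ arises in this way. The semialgebraic set $U_i\cap U_j$ has finitely many components, so $V$ has finite valence. Thus $Q$ acts properly and cocompactly on $\N$, and the Milnor--\v{S}varc Lemma applies.
\end{proof}

Fix $X_0\in\T$ and a finite symmetric generating set $\Sigma$ of $\mcg(S)$. For each $g\in\mcg(S)$, choose a vertex $\Phi(g)$ of $\N$ containing $\tilde p(gX_0)$.

\begin{prop}\label{prop:lip}
The map $\Phi\colon\mcg(S)\to\N$ is Lipschitz.
\end{prop}

\begin{proof}
For each $s\in\Sigma$, choose a path $c_s\colon[0,1]\to\T$ from $X_0$ to $sX_0$. The set $\h\setminus\D$ is open in $\R^6$, so $p\circ c_s$ is homotopic within it, rel endpoints, to a piecewise linear path $\alpha_s$. Lifting the homotopy, we may assume that $p\circ c_s=\alpha_s$.

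The action of $\Sp_4(\R)$ on $\h$ is given by rational functions. Therefore each of the finitely many sets
\[
A_{s,i}=\{(M,t)\in\Sp_4(\R)\times[0,1]: M\alpha_s(t)\in U_i\}
\]
is semialgebraic. By uniform finiteness there is a number $N$ such that, for all $s$, $i$ and $M$, the set $\{t:M\alpha_s(t)\in U_i\}$ is a union of at most $N$ relatively open subintervals of $[0,1]$.

Now let $g\in\mcg(S)$ and $s\in\Sigma$. The path $g c_s$ runs from $gX_0$ to $gsX_0$, and it projects to $\Psi(g)\alpha_s$. This projection misses $\D$, so it lies in $U$. Taking $M=\Psi(g)$, we obtain a cover of $[0,1]$ by at most $kN$ relatively open intervals, each mapped by $\Psi(g)\alpha_s$ into a single $U_i$.

The lifted path $\tilde p\circ(gc_s)$ maps each of these intervals into a single vertex of $\N$. Intervals that intersect give vertices that are equal or adjacent. As $[0,1]$ is connected, any two of these vertices are at distance at most $kN-1$. One of them meets $\Phi(g)$ and one of them meets $\Phi(gs)$. Hence
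\[
d_\N(\Phi(g),\Phi(gs))\le kN+1.
\]
The bound does not depend on $g$ or $s$, which proves the proposition.
\end{proof}

\subsection{Undistortion and convex cocompactness}\label{S:finish}

\begin{prop}\label{prop:retract}
For every finite set $F$ of mirrors, there is a coarsely Lipschitz retraction $\mcg(S)\to\I_F$, where $\I_F$ carries its own word metric.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:fill} and~\ref{lem:nerve}, the map
\[
\iota\colon\I_F\to\N,\qquad \iota(h)=q(h)\Phi(1),
\]
is a quasi-isometry. Let $\bar\iota$ be a coarse inverse. Proposition~\ref{prop:lip} shows that $\bar\iota\circ\Phi$ is coarsely Lipschitz.

For $h\in\I_F$, equation \eqref{E:equiv} shows that both $\iota(h)$ and $\Phi(h)$ contain $\tilde p(hX_0)$. They are therefore at distance at most $1$. So $\bar\iota\circ\Phi$ moves the points of $\I_F$ a bounded distance. Redefining it to be the identity on $\I_F$ gives the required retraction.
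\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subgroup $G_0=G\cap\I$ has finite index in $G$, so it is finitely generated. Its generators involve only finitely many of the $t_m$. Thus $G_0<\I_F$ for some finite set $F$.

A finitely generated subgroup of a free group acts cocompactly on a subtree of the Cayley tree. Nearest point projection to this subtree gives a coarsely Lipschitz retraction $\I_F\to G_0$. Composing with Proposition~\ref{prop:retract} gives a coarsely Lipschitz retraction $\mcg(S)\to G_0$. Since $G$ lies within bounded distance of $G_0$, a bounded modification gives a coarsely Lipschitz retraction $r\colon\mcg(S)\to G$.

Hence there is a constant $C$ such that, for every $g\in G$,
\[
d_G(1,g)=d_G(r(1),r(g))\le C\,d_{\mcg(S)}(1,g)+C.
\]
That is, $G$ is undistorted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
The Main Theorem of \cite{BBKL} states that a subgroup is convex cocompact if and only if it is finitely generated, undistorted and purely pseudo-Anosov. Together with Theorem~\ref{thm:main}, it shows that (1) implies (2). That (2) implies (3) is due to Hamenst\"adt \cite{Ham}; see also \cite{MS}. A hyperbolic group contains no $\Z^2$, so (3) implies (4).

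Finally, suppose that $g\in G$ has infinite order and is not pseudo-Anosov. Then some positive power of $g$ fixes an essential oriented curve. A suitable lift of this power to the extension commutes with an element of $\pi_1S$ representing the curve. The two elements generate a copy of $\Z^2$. So (4) implies (1).
\end{proof}

\section{Proof of Theorem~\ref{thm:bianchi}}\label{S:bianchi}

We find a copy of $\HH^3$ in $\h$ that is invariant under $\SL_2(\OO)$ and misses every mirror (Proposition~\ref{prop:miss}). Lifting it to $\T$ produces $\sigma$. The remaining assertions then follow from the action on homology.

\subsection{A hyperbolic space that misses the mirrors}

Put $\delta=i\sqrt D$, so that $\OO=\Z[(1+\delta)/2]$. On $\C^2$ define
\[
\omega(u,v)=\operatorname{Tr}_{\C/\R}\frac{\det(u,v)}{\delta}=\frac{2}{\sqrt D}\,\im\det(u,v).
\]
The dual of $\OO$ under the trace form is $\delta^{-1}\OO$. Hence $\omega$ is an integral, unimodular, alternating form on $\OO^2$, and we may identify $(\OO^2,\omega)$ with $(H,\omega)$. This gives inclusions $\SL_2(\C)<\Sp_4(\R)$ and $\SL_2(\OO)<\Sp_4(\Z)$.

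Consider the real linear map $J_0(z,w)=(-i\bar w,i\bar z)$. Direct computation gives $J_0^2=-1$ and
\[
\det(J_0u,J_0v)=-\overline{\det(u,v)},\qquad \det(u,J_0u)=i|u|^2.
\]
Thus $J_0\in\h$. Its stabilizer in $\SL_2(\C)$ is $\operatorname{SU}(2)$, so its orbit
\[
Y=\{gJ_0g^{-1}:g\in\SL_2(\C)\}
\]
is a copy of $\HH^3$ in $\h$. Since $\SL_2(\C)$ preserves $\det$, we have
\begin{equation}\label{E:imag}
\det(u,Ju)\in i\R\qquad\text{for all }J\in Y,\ u\in\C^2.
\end{equation}

\begin{prop}\label{prop:miss}
$Y$ is disjoint from $\D$.
\end{prop}

\begin{proof}
Suppose that $J\in Y$ lies on the mirror of a splitting $H'\oplus H''$. The form $\omega$ is unimodular on $H'$, so $H'$ has a basis $u,v$ with $\omega(u,v)=1$. The plane $H'\otimes\R$ is $J$--invariant, so $v=au+bJu$ with $a,b\in\R$. By \eqref{E:imag}, the number $\det(u,v)=b\det(u,Ju)$ is purely imaginary. The equation $\omega(u,v)=1$ then forces $\det(u,v)=\delta/2$. This is impossible, because $\det(u,v)\in\OO$ and $\delta/2\notin\OO$.
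\end{proof}

\subsection{Lifting and convex cocompactness}

\begin{proof}[Proof of Theorem~\ref{thm:bianchi}]
The space $Y$ is simply connected and lies in $\h\setminus\D$. By Theorem~\ref{thm:mess}, $\I$ permutes the components of $p^{-1}(Y)$ freely and transitively. Fix a component $\widetilde Y$. Since $\Psi$ is surjective, every $\gamma\in\SL_2(\OO)$ has exactly one preimage $\sigma(\gamma)\in\mcg(S)$ that preserves $\widetilde Y$. By uniqueness, $\sigma$ is a homomorphism.

To prove (1), suppose that $\sigma(\gamma)$ is not pseudo-Anosov. It has infinite order, so some power $\sigma(\gamma^n)$ with $n\geq1$ fixes an essential simple closed curve. Passing to a further power, we may assume that it also preserves the orientation and the sides of the curve.

The curve must be separating, because $\gamma^n$ has no eigenvalue of modulus $1$. The homology of one side then spans a $\gamma^n$--invariant real plane on which $\omega$ is nonzero. On the other hand, $\C^2$ is the sum of the two complex eigenlines of $\gamma^n$. As real representations of $\langle\gamma^n\rangle$ these are irreducible, since $\mu^n\notin\R$, and nonisomorphic, since $|\mu|\ne1$. They are therefore the only invariant real planes. But $\det$ vanishes on any complex line, and hence so does $\omega$. This contradiction proves (1).

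To prove (2), let $\Gamma<\SL_2(\OO)$ be finitely generated, with $\sigma(\Gamma)$ purely pseudo-Anosov. After passing to a subgroup of finite index, which does not affect the conclusion, we may assume that $\Gamma$ lies in a torsion-free finite index subgroup of $\SL_2(\OO)$.

Every parabolic element of $\SL_2(\OO)$ has a $\Z^2$ in its centralizer, whereas the centralizer of a pseudo-Anosov mapping class is virtually cyclic. Since $\sigma$ is injective, $\Gamma$ has no parabolics. By tameness \cite{Agol,CG} and the covering theorem \cite{Canary}, a finitely generated subgroup of the fundamental group of a finite volume hyperbolic $3$--manifold is geometrically finite or a virtual fiber. In a cusped manifold, virtual fibers contain parabolics. So $\Gamma$ is geometrically finite without parabolics, and its orbit map to $\HH^3$ is a quasi-isometric embedding.

Let $\|\cdot\|$ be the operator norm on $\C^2=H\otimes\R$. The element $\gamma$ moves the base point of $\HH^3$ a distance $2\log\|\gamma\|$. So there is a constant $C$ such that
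\[
d_\Gamma(1,\gamma)\le C\log\|\gamma\|+C\qquad\text{for all }\gamma\in\Gamma.
\]
Submultiplicativity of the norm gives a constant $C'$ such that $\log\|\Psi(g)\|\le C'd_{\mcg(S)}(1,g)$ for all $g\in\mcg(S)$. Taking $g=\sigma(\gamma)$ and combining the two inequalities shows that $\sigma(\Gamma)$ is undistorted. By \cite{BBKL}, it is convex cocompact.
\end{proof}

\end{document}
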